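# The threshold for almost all $K_{r+1}$-free graphs to be $r$-partite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that almost all $K_{r+1}$-free graphs on $n$ vertices are $r$-partite for $r$ up to
$$2\log_2 n-2\sqrt{\log_2 n/\ln 2}-O(\log\log n),$$
and that this is best possible apart from the last term. This answers a question of Balogh and Samotij. We also determine the asymptotic lower-tail rate of the clique number of $G(n,1/2)$.

## 1. Introduction

Throughout, $\log=\log_2$, $L=\log n$, $N=\binom n2$, and $n$ is sufficiently large. Asymptotic estimates are uniform in $r$. Let $\mathcal F$ be the set of $K_{r+1}$-free graphs on $V=[n]$, and put
$$I=N-\log|\mathcal F|=-\log \mathbb P\big(\omega(G(n,1/2))\le r\big).$$

### Previous results

Almost all graphs in $\mathcal F$ are known to be $r$-partite in the following ranges:

- $r=2$ (Erdős, Kleitman and Rothschild [8]);
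- $r$ fixed (Kolaitis, Prömel and Rothschild [11]);
- $r\le(\ln n)^{1/4}$ (Balogh, Bushaw, Collares, Liu, Morris and Sharifzadeh [2]);
- $r\le \ln n/(121\ln\ln n)$ (Balogh and Samotij [3]).

The last is the best result I know of. Balogh and Samotij suggested that the statement might hold for $r\le(2-\varepsilon)L$, and wrote that even removing the doubly logarithmic factor "will likely require significantly new ideas". Earlier, Mousset, Nenadov and Steger [12] proved $I\sim n^2/(2r)$ for $r\le(\log n)^{1/4}/2$. They raised the possibility that this persists up to the clique number of $G(n,1/2)$. For $r$ of order $L$ and at least a large constant below that clique number, Janson's inequality gives only $I=\Omega(n^2/L^4)$.

More efficient container lemmas have since appeared [5, 7]. I have not determined the exact range of $r$ they yield, but the usual container argument cannot reach $r=cL$ for any fixed $c>0$. Indeed, for a small constant $p$, the graph $G(n,p)$ is then typically $K_{r+1}$-free. Covering $\mathcal F$ by containers that each miss $\Omega(n^2/r)$ pairs therefore takes $e^{\Omega(n^2/r)}$ containers, whereas the argument can afford only $e^{o(n^2/r)}$.

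### New results

Let
$$r^*=2L-2\sqrt{L/\ln2}.$$

**Theorem 1.** *The proportion of graphs in $\mathcal F$ that are $r$-partite is*

*(a) $1-o(1)$ if $2\le r\le r^*-400\log L$;*

*(b) $o(1)$ if $r^*\le r\le n/(2L)$.*

The typical clique number of $G(n,1/2)$ is $2L-2\log L+O(1)$. Put $D=2L-2\log L-r$.

**Theorem 2.** *For every $\varepsilon>0$ there is $D_0$ such that, for large $n$ and all $r\ge2$ with $D\ge D_0$,*
$$I=(1\pm\varepsilon)\min\Big\{\frac{n^2}{2r},\ \frac{(\ln 2)D^2n^2}{4r^2}\Big\}.$$

Thus the Mousset–Nenadov–Steger formula holds up to $r^*$ and fails at $r^*+c\sqrt L$ for fixed $c>0$. Also, the probability that the clique number falls a large constant below its typical value is $\exp(-\Theta(n^2/\log^2n))$.

### Method

Our final step parallels the way Bastos, Benevides and Han [4] count Gallai colourings. They build an object one vertex at a time, isolate a maximal structured part, and show that every unwanted configuration either is rare or has few extensions.

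We count extensions of two different kinds. In Sections 4 and 5 we grow cliques in the graph of pairs that can safely be added to $G$. A typical $r$-clique there has few extensions, which forces an approximate $r$-partition. In Section 6 we isolate an $r$-partite part of $G$ and show that it has few non-$r$-partite extensions.

The main new ingredient is the switching in Lemma 4, which is in the spirit of the minimal fragments of Park and Pham [13]. Lemma 5 uses Chatterjee's exchangeable-pair argument [6], and Lemma 6 uses the Frieze–Kannan iteration [9]. Section 6 also draws on [1, 2, 11]. Apart from elementary entropy facts, the only results used without proof are the Chernoff and Janson inequalities [10].

### Notation

Graphs are identified with their edge sets and adjacency matrices. Let $h$ be the binary entropy function, and set $z(x)=1-h(x/2)$ for $x\in[0,1]$. Then $z$ decreases from $1$ to $0$. The expansion $z(1-y)=\frac1{\ln2}\sum_{k\ge1}\frac{y^{2k}}{2k(2k-1)}$ gives
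$$\frac{y^2}{2\ln2}\le z(1-y)\le\frac{y^2}{2\ln2}+y^4. \tag{1}$$

## 2. Constructions

Let $\mathrm{ex}\ge(1-1/r)N$ be the largest number of edges in an $r$-partite graph on $V$. Then
$$|\mathcal F|\ge2^{\mathrm{ex}},\qquad I\le N/r. \tag{2}$$

**Lemma 3.** *If $r\ge L$, $0\le y\le1/2$ and $r(1+y/\ln2)\ge2L-2\log L+6$, then $I\le Nz(1-y)+O(L)$.*

*Proof.* Let $p=(1-y)/2$. Since $\log(1/p)\ge1+y/\ln2$, we have $p^{r/2}\le L/(8n)$. In a uniformly random graph with $\lfloor pN\rfloor$ edges, the expected number of copies of $K_{r+1}$ is at most
$$\Big(\frac{en\,p^{r/2}}{r+1}\Big)^{r+1}\le\frac12.$$
Hence $|\mathcal F|\ge\frac12\binom N{\lfloor pN\rfloor}=2^{Nh(p)-O(L)}$. ∎

**Proof of Theorem 1(b).** The proportion of all graphs on $V$ that are $r$-partite is at most $r^n2^{n/2-n^2/(2r)}$.

If $2L<r\le n/(2L)$, this is at most $L^{-n}$, while Lemma 3 with $y=0$ gives $I=O(L)$.

If $r^*\le r\le2L$, it is at most $2^{-n^2/(4L)+O(n\log L)}$. Take $y=\sqrt{(\ln2)/L}-1/L$. Then $r(1+y/\ln2)\ge2L-O(1)$, so Lemma 3 and (1) give $I\le n^2/(4L)-\Omega(n^2L^{-3/2})$. ∎

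**Upper bound in Theorem 2.** If the first term is the minimum, use (2). Otherwise $D=O(\sqrt r)$ and $r\sim2L$. Lemma 3 with $y=(D+6)(\ln2)/r=o(1)$ gives
$$I\le(1+o(1))\frac{(\ln2)(D+6)^2n^2}{4r^2},$$
which suffices when $D_0$ is large. ∎

From now on, $2\le r\le2L-1$.

## 3. Extensions of a random clique-free graph

In this section $G$ is uniformly random in $\mathcal F$. Define
$$F(G)=\{e: G\cup\{e\}\in\mathcal F\}\supseteq G.$$
An *obstruction* of $G$ is an inclusion-minimal set $M$ of pairs such that $G\cup M\notin\mathcal F$. Let $b_j(G)$ be the number of obstructions whose pairs cover exactly $j$ vertices.

**Lemma 4.** *For $3\le j\le r+1$, we have $\mathbb E\,b_j(G)\le N\binom{r-1}{j-2}2^{\binom j2}$.*

*Proof.* Given $G$ and an obstruction $M$ on $j$ vertices, choose $f\in M$ and put $G'=G\cup(M\setminus\{f\})$. Minimality shows that $G'\in\mathcal F$, that $M\cap G=\emptyset$, and that every $K_{r+1}$ in $G'\cup\{f\}$ contains all of $M$.

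There are at most $|\mathcal F|N$ choices for $(G',f)$. For each, fix one $K_{r+1}$ in $G'\cup\{f\}$. Then $M$ is a $j$-vertex subgraph of this clique containing $f$, which leaves at most $\binom{r-1}{j-2}2^{\binom j2}$ choices. Finally, $G=G'\setminus M$. ∎

**Lemma 5.** *Fix a set $E$ of pairs and put $Y(G)=2|G\cap E|-|F(G)\cap E|$. For every nonempty $\mathcal C\subseteq\mathcal F$,*
$$\mathbb E[Y\mid G\in\mathcal C]\le rn\sqrt{\ln(|\mathcal F|/|\mathcal C|)}.$$

*Proof.* Deleting $e$ is a bijection from $\{G:e\in G\}$ to $\{G:e\in F(G)\setminus G\}$. Therefore, for $\xi\ge0$,
$$\mathbb E\,Ye^{\xi Y}
=\mathbb E\sum_{e\in G\cap E}\big(e^{\xi Y(G)}-e^{\xi Y(G-e)}\big)
\le\xi\,\mathbb E\Big[e^{\xi Y(G)}\sum_{e\in G\cap E}\big(Y(G)-Y(G-e)\big)\Big].$$
Here $Y(G)-Y(G-e)=2+|(F(G-e)\setminus F(G))\cap E|$. A pair $f\notin F(G)$ belongs to $F(G-e)$ only if $e$ lies in every $K_{r+1}$ of $G\cup\{f\}$. For each $f$ there are at most $\binom{r+1}2-1$ such edges $e$. So the last sum is at most $\big(\binom{r+1}2+1\big)N\le r^2N$.

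Integrating gives $\mathbb Ee^{\xi Y}\le e^{\xi^2r^2N/2}$. By Jensen's inequality,
$$\xi\,\mathbb E[Y\mid\mathcal C]\le\xi^2r^2N/2+\ln(|\mathcal F|/|\mathcal C|).$$
Now optimise $\xi$. ∎

For a matrix $A$, let $\|A\|_\square=\max_{X,X'\subseteq V}\big|\sum_{X\times X'}A\big|$. By bilinearity, this also bounds $|\sum_{u,v}\phi(u)\psi(v)A(u,v)|$ for all $\phi,\psi:V\to[0,1]$.

**Lemma 6.** *With probability $1-o(1)$, there is a symmetric $W:V^2\to[0,1]$ such that, with $F=F(G)$ and $\zeta(X)=\sum_{(u,v)\in X^2}z(W(u,v))$:*

- *(T1) $b_j(G)\le L^2n^2\binom{r-1}{j-2}2^{\binom j2}$ for $3\le j\le r+1$;*
- *(T2) $\|F-W\|_\square\le2n^{9/5}$;*
- *(T3) $\zeta(V)\le2I+n^{1.9}$.*

*Proof.* Property (T1) follows from Lemma 4, Markov's inequality and a union bound.

For each $G$, start with $A=0$. While $\|F(G)-A\|_\square>n^{9/5}$, take a rectangle $X\times X'$ witnessing this and add $\pm n^{-1/5}\mathbf 1_{X\times X'}$ to $A$, with the sign of the discrepancy. Each step reduces $\sum_{u,v}(F(G)-A)(u,v)^2$ by at least $n^{8/5}$. So there are at most $n^{2/5}$ steps, and at most $2^{3n^{7/5}}$ possible final matrices.

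Partition $\mathcal F$ according to the final matrix. With probability $1-o(1)$, the class $\mathcal C$ of $G$ satisfies $|\mathcal C|\ge2^{-n^{3/2}}|\mathcal F|$. Let $W$ be the average of $F(G')$ over $G'\in\mathcal C$. Convexity of the norm gives (T2).

Let $p_e$ be the proportion of graphs in $\mathcal C$ that contain $e$. Lemma 5 with $E=\{e:2p_e>W(e)\}$ gives $\sum_e(2p_e-W(e))_+\le rn^{7/4}$. Since $h$ is subadditive and increases on $[0,1/2]$,
$$h(p_e)\le h(W(e)/2)+h\big((p_e-W(e)/2)_+\big).$$
By concavity, the last terms sum to $O(rLn^{7/4})\le n^{1.8}$. Subadditivity of entropy now gives
$$N-I-n^{3/2}\le\log|\mathcal C|\le\sum_eh(p_e)\le N-\sum_ez(W(e))+n^{1.8}.$$
Since $\zeta(V)\le2\sum_ez(W(e))+n$, (T3) follows. ∎

In Sections 4 and 5 we fix $G$, $F$ and $W$ satisfying (T1)–(T3).

## 4. Cliques with few extensions

For a tuple $S=(v_1,\dots,v_i)$ and a vertex $u$, define
$$W(S)=\prod_{a<b}W(v_a,v_b),\qquad w_S(u)=\prod_aW(v_a,u),\qquad Z_S(u)=\sum_az(W(v_a,u)).$$

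**Lemma 7.** *Let $0<\eta\le1/4$. If $Z_S(u)\le Z\le2$ and $W(v_a,u)\ge\eta$ for all $a$, then*
$$w_S(u)\ge\eta^3\,2^{-\sqrt{2iZ/\ln2}}.$$

*Proof.* The function $(-\ln(1-y)-y)/y^2$ is increasing. At $y=1-\eta$ it is at most $\ln(1/\eta)$, because $2\eta\ln(1/\eta)\le2/e<1-\eta$. Thus
$$-\ln(1-y)\le y+y^2\ln(1/\eta)\qquad(0\le y\le1-\eta).$$
Apply this to $y_a=1-W(v_a,u)$. By (1), $\sum y_a^2\le2Z\ln2<3$. By Cauchy–Schwarz, $\sum y_a\le\sqrt{2iZ\ln2}$. ∎

Given $U\subseteq V$, put $\kappa_i=\sum_{S\in U^i}W(S)$, with $\kappa_0=1$. Then
$$\kappa_{i+1}=\sum_{S\in U^i}W(S)\sum_{u\in U}w_S(u). \tag{3}$$

**Lemma 8.** *Suppose that $L^{-180}\le\theta\le1$, $0\le\lambda\le2/\sqrt r$ and*
$$r(1+\lambda)\le2L-2\log L-2\log(1/\theta)-50. \tag{4}$$
*Suppose also that, for all $0\le i\le r-1$ and $S\in U^i$,*
$$\sum_{u\in U}w_S(u)\ge m_i:=\theta n2^{-\lambda i}. \tag{5}$$
*Then $\kappa_r>0$ and $\kappa_{r+1}\le n^{0.81}\kappa_r$.*

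*Proof.* We have $n\ge m_i\ge n^{1-o(1)}$ for $i\le r$. By (3), $\kappa_{i+1}\ge m_i\kappa_i>0$ for $i<r$.

*Step 1: comparing $W$ with $F$.* A *mixed sum of order $i$* is obtained from the sum defining $\kappa_i$ by replacing $W(v_a,v_b)$ with $F(v_a,v_b)$ for some fixed set of index pairs $\{a,b\}$. We show by induction that, for $i\le r$, every such sum is at most $2\kappa_i$. This is trivial for $i\le1$.

Let $2\le i\le r+1$, and make the replacements one at a time. When replacing the factor for $\{a,b\}$, fix the other $i-2$ vertices. The remaining factors involving $v_a$ or $v_b$ have product $\phi(v_a)\psi(v_b)$, where $0\le\phi,\psi\le1$. By (T2), the sum changes by at most $2n^{9/5}$ times a mixed sum of order $i-2$. Hence every mixed sum of order $i$ differs from $\kappa_i$ by at most
$$2i^2n^{9/5}\kappa_{i-2}.$$
For $i\le r$ this is $o(\kappa_i)$, which completes the induction. For $i=r+1$ it gives
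$$\kappa_{r+1}\le k+n^{4/5+o(1)}\kappa_r, \tag{6}$$
where $k$ is the number of ordered $(r+1)$-cliques in $F[U]$.

*Step 2: bounding $k$.* The edge set of each such clique contains an obstruction of $G$. This obstruction is not a single pair, since all pairs of the clique lie in $F$. Choosing the obstruction, the positions of its vertices, and then the rest of the clique gives
$$k\le\sum_{j=3}^{r+1}b_j(G)(r+1)^j\cdot2\kappa_{r+1-j}\le2n\kappa_r\sum_{j=3}^{r+1}\beta_j,
\qquad\beta_j=\frac{b_j(G)(r+1)^j}{m_{r+1-j}\cdots m_r}.$$
By (T1),
$$\beta_j\le L^2n^2\binom{r-1}{j-2}B_j^{\,j},\qquad
B_j=\frac{2L}{\theta n}\,2^{(j-1)/2+\lambda(r-(j-1)/2)}.$$

If $3\le j\le L/4$, then $\binom{r-1}{j-2}\le(2L)^j$ and $2LB_j\le n^{-7/8+o(1)}$. So $\beta_j\le n^{-0.55}$.

If $j>L/4$, then $r$ is large and $\lambda<1$. Hence $B_j\le B_{r+1}\le2^{-24}$ by (4). Since $\binom{r-1}{j-2}\le2^r\le n^2$, we get $\beta_j\le n^52^{-24j}\le n^{-1}$.

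Thus $k\le n^{1/2}\kappa_r$, and (6) finishes the proof. ∎

## 5. Approximate structure and the lower tail

Put $\Delta(U)=\max_{v\in U}\sum_{u\in U}z(W(u,v))$. Then
$$\sum_{u\in U}Z_S(u)\le i\Delta(U)\qquad(S\in U^i). \tag{7}$$
An *$\alpha$-core* is a set $U\subseteq V$ minimising $\zeta(U)-\alpha|U|^2$. Comparing a nonempty $\alpha$-core $U$ with the sets $U\setminus\{v\}$ shows that
$$\Delta(U)\le\alpha|U|+1/2. \tag{8}$$

Set $\tau=L^{-12}$. In the next two results we assume
$$L^{-2}\le\rho\le1/r,\qquad\lambda=\sqrt{2\rho/\ln2},\qquad r(1+\lambda)\le2L-400\log L. \tag{H}$$

**Lemma 9.** *Assume (H). If $|U|\ge\tau^2n$ and $\Delta(U)\le(1+2\tau)\rho|U|$, then*

*(a) $r\Delta(U)\ge(1-2\tau^3)|U|$;*

*(b) $G[U]$ can be made $r$-partite by deleting at most $6\tau n^2$ edges.*

*Proof.* Let $\eta=\tau^4$. Since $h(\eta/2)\le\tau^3$,
$$x<\eta\quad\Longrightarrow\quad z(x)>1-\tau^3. \tag{9}$$

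*Step 1: short tuples have many extensions.* Let $S\in U^i$ with $i\le r-1$. By (7), the average of $Z_S$ over $U$ is at most $(i+\frac14)\rho$. By Markov's inequality, at least $|U|/(4r)$ vertices $u\in U$ satisfy
$$Z_S(u)\le(i+\tfrac12)\rho\le1-\tfrac1{2r}.$$
For these vertices, (9) and Lemma 7 give $w_S(u)\ge\eta^32^{-\lambda(i+1/4)}$. So (5) holds with $\theta=\tau^{15}=L^{-180}$. Condition (4) follows from (H), and Lemma 8 gives $\kappa_{r+1}\le n^{0.81}\kappa_r$.

*Step 2: an $r$-tuple with few extensions.* For $R\in U^{r-1}$, put
$$Q(R)=\sum_{u,u'\in U}w_R(u)w_R(u')W(u,u').$$
Then $\sum_RW(R)Q(R)=\kappa_{r+1}$.

Choose $S=(v_1,\dots,v_r)\in U^r$ with probability $W(S)/\kappa_r$, and let $S_j$ be $S$ with $v_j$ removed. Since $\mathbb P(S_j=R)\le nW(R)/\kappa_r$, we have $\mathbb E\,Q(S_j)\le n\kappa_{r+1}/\kappa_r$. Also $\mathbb E\sum_{u\in U}w_S(u)=\kappa_{r+1}/\kappa_r$. We can therefore fix $S$ with
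$$n\sum_{u\in U}w_S(u)+\sum_{j=1}^rQ(S_j)\le n^{1.82}. \tag{10}$$

*Step 3: the partition.* Let
$$X=\{u\in U:w_S(u)\ge n^{-0.01}\},\qquad X'=\{u\in U\setminus X:Z_S(u)>3/2\}.$$
By (10), $|X|\le n^{0.83}$.

Every $u\in U\setminus(X\cup X')$ has $W(v_j,u)<\eta$ for some $j$. Otherwise Lemma 7 would give $w_S(u)\ge n^{-o(1)}$. Assign $u$ to a set $U_j$ for one such $j$. By (9), $Z_S(u)>1-\tau^3$. Thus (7) gives
$$r\Delta(U)\ge(1-\tau^3)(|U|-|X|)+|X'|/2\ge(1-2\tau^3)|U|+|X'|/2.$$
This proves (a). Since $r\Delta(U)\le(1+2\tau)|U|$, it also gives $|X'|\le5\tau n$.

For $u\in U_j$ we have $Z_{S_j}(u)\le\frac12+\tau^3$. By (9) and Lemma 7, $w_{S_j}(u)\ge n^{-0.01}$. Using $G\subseteq F$, (T2) and (10), we obtain
$$\sum_je(G[U_j])\le\sum_j\big(n^{0.02}Q(S_j)+2n^{9/5}\big)\le n^{1.85}.$$
Deleting these edges and all edges meeting $X\cup X'$ proves (b). ∎

**Proposition 10.** *Assume (H). Then $I\ge(1-o(1))\rho n^2/2$. If $\rho=1/r$, then $G$ can be made $r$-partite by deleting at most $n^2/L^{11}$ edges.*

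*Proof.* We claim that
$$\zeta(X)\ge(1-3\tau^3)\rho|X|^2-\tau^4n^2\qquad\text{for all }X\subseteq V. \tag{11}$$
Otherwise, a $(1-3\tau^3)\rho$-core $U$ also violates (11), so $|U|\ge\tau^2n$. By (8), $\Delta(U)<(1-2\tau^3)\rho|U|$, contradicting Lemma 9(a). Taking $X=V$ and using (T3) proves the bound on $I$.

Now let $\rho=1/r$, and let $U$ be a $(1+\tau)/r$-core. By (11), the minimality of $U$, (T3) and (2),
$$-\tau|U|^2-4\tau^3n^2\le r\zeta(U)-(1+\tau)|U|^2\le r\zeta(V)-(1+\tau)n^2\le-\tau n^2+rn^{1.9}.$$
Hence $|U|\ge(1-5\tau^2)n$. By (8), Lemma 9 applies to $U$. So it suffices to delete $(6\tau+5\tau^2)n^2\le n^2/L^{11}$ edges. ∎

**Lower bound in Theorem 2.** If $D>L^{1/3}$, apply Proposition 10 with
$$\rho=\min\Big\{\frac1r,\ \frac{\ln2}2\Big(\frac{D-400\log L}r\Big)^2\Big\},$$
which satisfies (H).

Now suppose $D_0\le D\le L^{1/3}$. Fix $\delta\in(0,1/4)$, small in terms of $\varepsilon$, and put
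$$\lambda=(1-\delta)D/r,\qquad\rho=\lambda^2(\ln2)/2,\qquad\theta=\delta^2/128.$$
Then $\rho r=o(1)$ and $r(1+\lambda)=2L-2\log L-\delta D$. For large $D_0$, condition (4) holds and $\rho\ge L^{-2}$.

Suppose that $\zeta(V)\le(1-2\delta)\rho n^2$. A $(1-\delta)\rho$-core $U$ then has $|U|\ge\delta n$, and (8) gives $\Delta(U)\le(1-\delta/2)\rho|U|$. For every $i\le r$ and $S\in U^i$, Markov's inequality gives at least $\delta|U|/2$ vertices $u\in U$ with $Z_S(u)\le i\rho=o(1)$. Lemma 7 applies to these vertices with $\eta=1/4$.

Therefore (5) holds for all $i\le r$, including $i=r$. By (3), $\kappa_{r+1}\ge n^{1-o(1)}\kappa_r$, contradicting Lemma 8.

Thus $\zeta(V)>(1-2\delta)\rho n^2$, and (T3) completes the proof. ∎

## 6. Exact structure

We prove Theorem 1(a). Let $2\le r\le r^*-400\log L$. Then (H) holds with $\rho=1/r$, because $r\lambda=\sqrt{2r/\ln2}\le2\sqrt{L/\ln2}$.

For each $G\in\mathcal F$, fix an ordered partition $\Pi=(V_1,\dots,V_r)$ that minimises the number of edges inside parts. Let $T$ be the graph of these edges. By Lemma 6 and Proposition 10, almost all $G$ have $|T|\le n^2/L^{11}$, and we consider only these. There are at most $2^{2n^2/L^{10}}$ possibilities for $T$, and at most $2^{3n^2/L^{10}}$ for $(\Pi,T)$.

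Let $e(\Pi)\le\mathrm{ex}$ be the number of pairs joining different parts. Let $H_\Pi$ be the random graph containing each such pair independently with probability $1/2$.

### Rare configurations

Call $\Pi$ *balanced* if every part has at least $n/(2r)$ vertices. Since
$$e(\Pi)=\Big(1-\frac1r\Big)\frac{n^2}2-\frac12\sum_i\Big(|V_i|-\frac nr\Big)^2,$$
an unbalanced partition has $e(\Pi)\le\mathrm{ex}+n/2-n^2/(8r^2)$. By (2), such partitions account for $o(|\mathcal F|)$ graphs. From now on $\Pi$ is balanced.

Put $a=\lceil n/L^3\rceil$. Call a graph *rich* for $\Pi$ if, for all $a$-element sets $A_i\subseteq V_i$ $(1\le i\le r)$, it has a $K_r$ with one vertex in each $A_i$.

Fix such sets, and let $\mu$ be the expected number of these cliques in $H_\Pi$. Janson's inequality bounds the probability that there are none by $\exp(-\mu^2/(2\overline\Delta))$. Here $\overline\Delta$ is the expected number of ordered pairs of these cliques, possibly equal, that share an edge. We have
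$$\frac{\overline\Delta}{\mu^2}\le\sum_{j=2}^r\binom rj a^{-j}2^{\binom j2}\le\sum_{j=2}^r\Big(\frac{r2^{(j-1)/2}}a\Big)^j\le\frac{2r^3}{a^2}.$$
For the last inequality, note that the logarithm of the summand is convex in $j$, and that $r\le2L-\sqrt L$. The summand equals $2r^2/a^2$ at $j=2$, and it is $2^{-\Omega(L^{3/2})}$ at $j=2L-\sqrt L$.

A union bound over the sets $A_i$ gives
$$\mathbb P(H_\Pi\text{ is not rich})\le2^n\exp\big(-n^2/(32L^9)\big). \tag{12}$$
Richness depends only on edges between parts. Summing over $(\Pi,T)$ therefore shows that the non-rich graphs also number $o(|\mathcal F|)$.

### Counting the remaining extensions

Fix a balanced $\Pi$. We count the rich $G\in\mathcal F$ with this partition and $T\ne\emptyset$. They have two properties.

1. *The maximum degree of $T$ is less than $a$.* By minimality of $\Pi$, a vertex with $a$ neighbours in its own part has at least $a$ in every part. Richness would then give a $K_{r+1}$.

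2. *For each edge $uv\in T$, some other part $V_j$ contains fewer than $a$ common neighbours of $u$ and $v$.* Otherwise richness gives a $K_{r-1}$ in their common neighbourhood.

Let $s=\lfloor n/(8r)\rfloor$. Take a maximal matching of $T$, keeping only $s$ edges if it is larger. Call the result $M$, and let $t=|M|\in[1,s]$. There are at most $(rn^2)^t$ choices for $M$ together with the indices $j$ from property 2.

If $t<s$, every edge of $T$ meets $V(M)$, so property 1 leaves at most $n^{2at}$ choices for $T$. If $t=s$, we use the overall bound $2^{2n^2/L^{10}}$. In either case there are at most $2^{3tn/L^2}$ choices.

For $uv\in M$ with index $j$, the set $V_j\setminus V(M)$ has at least $n/(4r)$ vertices. In $H_\Pi$, the number of common neighbours of $u$ and $v$ in this set is binomial with mean at least $n/(16r)\ge2a$. By Chernoff's inequality, it is less than $a$ with probability at most $e^{-n/(128r)}$. For different edges of $M$, these events involve disjoint sets of pairs and so are independent.

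The number of graphs being counted is therefore at most
$$2^{e(\Pi)}\sum_{t\ge1}\Big(rn^2\,2^{3n/L^2}e^{-n/(128r)}\Big)^t\le2^{e(\Pi)}e^{-n/(300L)}. \tag{13}$$

### Summing over partitions

By (12) and Chernoff's inequality, with probability at least $1/2$ the graph $H_\Pi$ is rich and every vertex has more than $ra$ neighbours in each other part. We claim that such a graph has only one proper $r$-colouring, up to permuting colours.

In any proper $r$-colouring, some colour $c_i$ appears at least $n/(2r^2)\ge a$ times in $V_i$. By richness, no colour appears at least $a$ times in each of two parts. Hence the $c_i$ are distinct, and fewer than $ra$ vertices of $V_j$ have a colour other than $c_j$. Every vertex outside $V_j$ thus has a neighbour of colour $c_j$. It follows that all of $V_i$ has colour $c_i$, proving the claim.

Consequently,
$$\sum_{\Pi\text{ balanced}}2^{e(\Pi)}\le2\,r!\,|\mathcal F|.$$
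By (13), the remaining non-$r$-partite graphs number at most $2\,r!\,e^{-n/(300L)}|\mathcal F|=o(|\mathcal F|)$. This proves Theorem 1(a). ∎

Theorem 1 leaves open the behaviour inside the window $r^*-400\log L<r<r^*$. The constant $400$ has not been optimised.
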